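\documentclass{article}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\cc}{\mathfrak c}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}

\title{Sharp almost sure bounds for random multiplicative functions\\ in all arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Steinhaus or Rademacher random multiplicative function $f$ and a nondecreasing function $\psi\geqslant1$, we show that the bound
$$
\sum_{\substack{n\leqslant x\\ n\equiv a \bmod q}}f(n)\ll\sqrt x\,(\log\log x)^{1/4}\,\psi\big(\min\{\log q,\sqrt{\log\log x}\}\big)^{1/2}
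$$
holds almost surely, uniformly in $x$, $q$ and $a$, if and only if $\sum_k1/\psi(k)$ converges. The case $q=1$ is the optimal bound $\sqrt x(\log\log x)^{1/4}$. For the maximum over all progressions the exponent of $\log\log x$ is $1/2$, and we obtain an exact integral test.
\end{abstract}

\section{Introduction}
This paper determines how large the sums of a random multiplicative function can be, almost surely, when all arithmetic progressions are considered at once. We work with the two usual models. In both, the values $f(p)$ at the primes are independent. In the \textit{Steinhaus} model they are uniform on the unit circle and $f$ is completely multiplicative. In the \textit{Rademacher} model they are uniform on $\{\pm1\}$, and $f$ is multiplicative and supported on the squarefree integers. We write $\log_k$ for the $k$-th iterate of the logarithm, and
$$
M_f(x;q,a):=\sum_{\substack{n\leqslant x\\ n\equiv a\bmod q}}f(n),\qquad M_f(x):=M_f(x;1,1).
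$$

For independent signs, the largest fluctuations of the partial sums have order $\sqrt{x\log_2x}$. The multiplicative problem goes back to Wintner \cite{Wintner}, who obtained $M_f(x)\ll x^{1/2+\varepsilon}$ almost surely in the Rademacher model. Hal\'asz \cite{Halasz} replaced $x^\varepsilon$ by $\exp(C\sqrt{\log_2x\log_3x})$, and Lau--Tenenbaum--Wu \cite{LTW} and Basquin \cite{Basquin} replaced it by $(\log_2x)^{2+\varepsilon}$. After work of Mastrostefano \cite{Mas} on integers with a large prime factor, Caich \cite{Caich} proved in both models that almost surely
\begin{equation}\label{caich}
M_f(x)\ll\sqrt x(\log_2x)^{3/4+\varepsilon}.
\end{equation}

In the other direction, Harper \cite{HarperLarge} showed that for any $V(x)\to\infty$, the inequality $|M_f(x)|\geqslant\sqrt x(\log_2x)^{1/4}/V(x)$ almost surely has arbitrarily large solutions. His conjecture that $1/4$ is the right exponent was proved by Durkan--Pearce-Crump \cite{DPC} and, independently, by Verreault \cite{Ver}. The best bound we know of is Verreault's, which gives
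$$
M_f(x)\ll\sqrt x(\log_2x)^{1/4}(\log_3x)^{1+\varepsilon}.
$$
Buraczewski--Iksanov \cite{BI} proved a self-normalized law of the iterated logarithm in the Rademacher model, and left open whether the last factor can be removed.

We remove this factor, extend the bound to all progressions simultaneously, and find the exact cost of the uniformity.

\begin{theorem}\label{main}
Let $\psi:[0,\infty)\to[1,\infty)$ be nondecreasing. The following holds in both models.

{\rm(i)} If $\sum_{k\geqslant1}1/\psi(k)<\infty$, then almost surely, uniformly for $x\geqslant16$, $q\geqslant1$ and $a\in\mathbb Z$,
\begin{equation}\label{upper}
M_f(x;q,a)\ll_{f,\psi}\sqrt x\,(\log_2x)^{1/4}\,\psi\big(\min\{\log q,\sqrt{\log_2x}\}\big)^{1/2}.
\end{equation}

{\rm(ii)} If $\sum_{k\geqslant1}1/\psi(k)=\infty$, then almost surely
\begin{equation}\label{lower}
\limsup_{x\to\infty}\frac{\max_{q,a}|M_f(x;q,a)|}{\sqrt x\,(\log_2x)^{1/4}\,\psi(\sqrt{\log_2x})^{1/2}}=\infty.
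\end{equation}
Moreover, for any given function $Q(x)\to\infty$, the bound \eqref{upper} almost surely fails even in the range $q\leqslant Q(x)$.
\end{theorem}

Taking first $q=1$, and then $\psi(k)=k\,g(2\log k)$ for $k\geqslant1$, we get the following.

\begin{corollary}
Almost surely $M_f(x)\ll\sqrt x(\log_2x)^{1/4}$. If $g\geqslant1$ is nondecreasing, the bound
$$
\max_{q,a}|M_f(x;q,a)|\ll\sqrt{x\,(\log_2x)\,g(\log_3x)}
$$
has probability $1$ when $\sum_k1/g(k)<\infty$, and probability $0$ otherwise.
\end{corollary}

The first bound is optimal, by Harper's theorem. By the second, all progressions together obey the bound $\sqrt{x\log_2x}\,(\log_3x)^{1/2+\varepsilon}$, which is smaller than \eqref{caich}, and this is false for $\varepsilon=0$. Thus Harper's exponent $1/4$ does not hold uniformly in the modulus. The progressions that give \eqref{lower} have $\log q\asymp\sqrt{\log_2x}$. They contain only about $x/q$ terms, yet their sums exceed the full sum by a power of $\log_2x$. The same scale governs the typical size of sums over short intervals, see Caich \cite{CaichShort} and Harper--Soundararajan--Xu \cite{HSX}. We do not study implied constants, nor the saving to be expected for much larger moduli.

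\section{Sketch of the proof}
This section is only a guide. Following \cite{Halasz,LTW,Caich}, we sort the integers by the size of their largest prime factor. Perron's formula then leads to Euler products twisted by $\chi(n)n^{-it}$. As in Harper's work \cite{HarperLow}, the normalized square of the product up to $\exp(2^j)$ behaves like a critical branching random walk at time $j$. We borrow from that theory the change of measure, the barriers and the derivative martingale \cite{BK,AS,BM}.

The characters modulo $q$ carry a total expected mass $1/q$. With probability about $1/(q\Psi)$, a single short interval of frequencies acquires the mass $\Psi$ at some time. After $k$ more steps this mass has fallen to $\Psi/\sqrt k$, and it has produced $\e^{ck}$ nearly independent values of $M_f(x;q,a)/\sqrt x$. The largest of these has size $\Psi^{1/2}k^{1/4}$. This explains the series $\sum_q1/(q\psi(\log q))$. The ascent takes time about $(\log q)^2$, which explains the minimum in \eqref{upper}.

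For the upper bound we therefore need a maximal inequality with tail exactly $1/K$ (Proposition \ref{weak}). There are two difficulties. First, if the primes are revealed in increasing order, the conditional variance involves a moving friability parameter. We reveal them in interlaced batches instead, and a large sieve inequality then bounds the variance by the mass, uniformly in $x$ and $a$. Second, the mass should exceed its usual size by unbounded factors at exceptional times, as it does for branching random walks \cite{AS}. We show that any such excess lies in few short intervals, for which the supremum over $x$ is cheap.

For the lower bound we show that the rare ascents occur infinitely often. As in \cite{HarperLarge}, we then condition on the small primes. We conclude with Sudakov's minoration.

\section{Preliminary results}
\subsection{Notation}
We write $P(n)$ for the largest prime factor of $n$, with $P(1)=1$, and $\tau_k$ for the $k$-fold divisor function. The norm $\|\cdot\|_k$ is that of $L^k$. The letters $c,C$ denote positive constants that may change from line to line.

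Put $y_2=1$ and $y_j=\exp(2^j)$ for $j\geqslant3$. Let $\mathcal P_j$ be the set of primes in $(y_{j-1},y_j]$, and let $\F_j$ be generated by the $f(p)$ with $p\leqslant y_j$. Conditioning on $\F_j$ is denoted by $\E_j$ and $\PP_j$.

A \textit{frequency} is a pair $u=(\chi,t)$, where $\chi$ is a Dirichlet character and $t\in\mathbb R$. We put $u(n)=\chi(n)n^{-it}$, and ${\rm d}u$ is counting measure times Lebesgue measure. For $\alpha\geqslant-2^{-j}$ set
$$
F_j^\alpha(u):=\sum_{P(n)\leqslant y_j}\frac{f(n)u(n)}{n^{1/2+\alpha}},\qquad
Z_j^\alpha:=\frac{|F_j^\alpha|^2}{\E|F_j^\alpha|^2},\qquad
\xi_j^\alpha:=\log\frac{Z_j^\alpha}{Z_{j-1}^\alpha}.
$$
We omit $\alpha$ when it is $0$. The variable $Z_j^\alpha(u)$ is a product over $p\leqslant y_j$ of independent factors of mean $1$, of the form
\begin{equation}\label{factor}
1+X_p=\exp\big(2p^{-1/2-\alpha}\Re(f(p)u(p))+O(1/p)\big).
\end{equation}
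So Hoeffding's inequality gives, with an absolute constant $C$,
\begin{equation}\label{subg}
\E\exp(k|\xi_j^\alpha(u)|)\leqslant\e^{Ck^2}\qquad(k\geqslant1).
\end{equation}
Let $\Q_u$ be the probability with density $Z_j(u)$ on each $\F_j$, and let $\E^u$ be its expectation. The $f(p)$ remain independent under $\Q_u$. For $i\geqslant j$ and $\F_i$-measurable $H$ we have $\E_j[Z_i(u)H]=Z_j(u)\E^u_j[H]$, and we use this without comment.

A \textit{family} is a set $B=\mathcal X\times I$ with a weight $w=w(\chi)>0$ and a starting time $j_0$, subject to the following conditions.
\begin{itemize}
\item $\mathcal X$ is a set of characters to moduli at most $Q$, and $\chi\overline{\chi'}$ is nonprincipal for distinct $\chi,\chi'\in\mathcal X$.
\item $I\subset[-T,T)$ is a union of intervals $[n/2,(n+1)/2)$, where $T\geqslant1$.
\item $\log(QT)\leqslant C_0j_0$ for a constant $C_0$, and $j_0$ is large in terms of $C_0$.
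\end{itemize}
Constants may depend on $C_0$, but not otherwise on the family. A \textit{cell of generation} $j$ is a subset $\cc=\{\chi\}\times[n2^{-j},(n+1)2^{-j})$ of $B$. We put
$$
W:=\int_Bw\dd u,\qquad {\rm d}\mu_j:=Z_jw\dd u,\qquad m_j:=2^{-j}Z_jw,\qquad [g]_j^2:=\sum_{\cc}\Big(\int_\cc|g|\dd u\Big)^2,
$$
where $\cc$ runs over the cells of generation $j$. Thus $\mu_j(\cc)$ is the average of $m_j$ on $\cc$. Note that $[g]_{j+1}^2\leqslant[g]_j^2\leqslant2^{-j}\int|g|^2$.

\subsection{Known tools}
\begin{lemma}[Hypercontractivity]\label{hyper}
For complex $a_n$ and integers $k\geqslant1$, we have $\|\sum a_nf(n)\|_{2k}^2\leqslant\sum|a_n|^2\tau_{2k-1}(n)$.
\end{lemma}
\begin{proof}
See \cite{Bonami,Halasz} and \cite[Lemma 3.1]{Caich}.
\end{proof}

\begin{lemma}\label{rosen}
For complex martingale differences $d_i$ with respect to a filtration $(\mathcal G_i)$, and $k\geqslant2$,
$$
\Big\|\max_n\Big|\sum_{i\leqslant n}d_i\Big|\Big\|_k\ll\sqrt k\,\Big\|\Big(\sum_i\E[|d_i|^2\mid\mathcal G_{i-1}]\Big)^{1/2}\Big\|_k+k\,\big\|\max_i|d_i|\big\|_k .
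$$
In particular, if $\E[|d_i|^k\mid\mathcal G_{i-1}]\leqslant s_i^k$, the left side is $\ll_k\|(\sum s_i^2)^{1/2}\|_k$.
\end{lemma}
\begin{proof}
See \cite[Theorem 4.1]{Pinelis}.
\end{proof}

\begin{lemma}\label{efron}
Let $\Phi$ be a real function of finitely many $f(p)$, and let $\Phi^{(p)}$ be its value when $f(p)$ is replaced by an independent copy. For $k\geqslant2$ we have $\|\Phi-\E\Phi\|_k\ll\sqrt k\,\|(\sum_p|\Phi-\Phi^{(p)}|^2)^{1/2}\|_k$.
\end{lemma}
\begin{proof}
See \cite[Theorem 2]{BBLM}.
\end{proof}

\begin{lemma}[Sudakov minoration]\label{sudakov}
Consider $H\geqslant2$ finitely supported complex vectors $(a_{n,p})_p$ at mutual $\ell^2$-distances at least $d$, with $|a_{n,p}|\leqslant d/\sqrt{\log H}$. For any complex numbers $b_n$,
$$
\PP\Big[\max_n\Big|b_n+\sum_pa_{n,p}f(p)\Big|\geqslant c\,d\sqrt{\log H}\Big]\geqslant c.
$$
\end{lemma}
\begin{proof}
For real vectors, random signs and $b_n=0$, the expected maximum is $\gg d\sqrt{\log H}$ by \cite[Theorem 6.4.1]{Talagrand}. In general, multiply the $f(p)$ by independent signs and condition on $f$. Placing the real and imaginary parts of each vector side by side, we get the same bound for the expectation. The Khinchine--Kahane and Paley--Zygmund inequalities turn it into a bound with probability $\gg1$. By symmetry, adding the $b_n$ at most halves this probability.
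\end{proof}

\subsection{New tools}
Fix a family. Lemmas \ref{sieve}, \ref{walk} and \ref{reg} adapt standard facts to our setting. The other three lemmas control the fluctuations of the mass.

For $j>j_0$ and an integer $1\leqslant H\leqslant j^2$, we split $\mathcal P_j$ into the \textit{batches}
$$
\mathcal P_{j,r}:=\{p\in\mathcal P_j:\lfloor HT\log p\rfloor\equiv r\bmod H\}\qquad(1\leqslant r\leqslant H).
$$
We write $\widehat g(n)=\int g(u)u(n)\dd u$.

\begin{lemma}\label{sieve}
For $g\in L^2(B)$,
$$
\sum_{p\in\mathcal P_{j,r}}\frac1p\ll\frac1H,\qquad
\sum_{p\in\mathcal P_{j,r}}\frac{|\widehat g(p)|^2}p\ll\frac1{H2^j}\int|g|^2,\qquad
\sum_{p\in\mathcal P_j}\frac{|\widehat g(p)|^2}p\ll[g]_j^2.
$$
\end{lemma}
\begin{proof}
Let $J=[n/T,(n+1)/T)$, and let $\sum^J$ run over the $p\in\mathcal P_{j,r}$ with $\log p\in J$. These are the primes whose logarithm lies in a certain interval of length at most $1/(HT)$. Since $Q^2\leqslant(\log y_{j-1})^{O(1)}$, the Siegel--Walfisz theorem \cite[Chapter 11]{MV} shows that $\sum^J\chi\overline{\chi'}(p)/p$ is $O(1/(HT2^j))$ if $\chi=\chi'$, and $O(\exp(-c2^{j/2}))$ otherwise. This gives the first bound, and also
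\begin{equation}\label{orth}
{\sum}^J\frac1p\Big|\sum_\chi a_\chi\chi(p)\Big|^2\ll\frac1{HT2^j}\sum_\chi|a_\chi|^2.
\end{equation}
Put $h_p(z)=\sum_\chi\chi(p)\int g(\chi,t)\e^{-itz}\dd t$. For $\log p\in J$ we have
$$
|\widehat g(p)|^2=|h_p(\log p)|^2\ll T\int_J|h_p|^2+T^{-1}\int_J|h_p'|^2.
$$
Apply \eqref{orth} under the integrals, sum over $J$ and use Plancherel's formula. This proves the second bound, for any $g$ supported on $\mathcal X\times[-2T,2T]$.

Finally, convolve $g$ in $t$ with $2^j\one_{[0,2^{-j}]}$. This multiplies $|\widehat g(p)|$ by a factor $\asymp1$, and the new function has squared norm $\ll2^j[g]_j^2$. The second bound with $H=1$ now gives the third.
\end{proof}

\begin{lemma}\label{conc}
Let $j_0\leqslant l<j$, $\alpha\geqslant-2^{-j}$ and $\xi=\xi_{l+1}^\alpha+\dots+\xi_j^\alpha$. Let $\phi_u:\mathbb R\to\mathbb R$ be deterministic and locally Lipschitz, with $|\phi_u(z)|+|\phi_u'(z)|\leqslant g(u)\e^{2|z|}$. Then $\Phi=\int_B\phi_u(\xi(u))\dd u$ satisfies
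$$
\|\Phi-\E\Phi\|_k\leqslant\e^{Ck(j-l)}[g]_l\qquad(k\geqslant2).
$$
\end{lemma}
\begin{proof}
Put $y=y_l$ and $g_1=g\e^{2|\xi|}$. By Minkowski's inequality and \eqref{subg}, $\|[g_1]_l\|_k\leqslant\e^{Ck(j-l)}[g]_l$. There are $\e^{O(l)}\leqslant y^{1/2}$ cells of generation $l$, so $y^{-1/4}\int g_1\leqslant[g_1]_l$.

Replace $\phi_u(z)$ by its average over $[z,z+y^{-1/4}]$. This changes $\Phi$ by $O(y^{-1/4}\int g_1)$, which is acceptable, and now $\phi_u''(z)\ll y^{1/4}g(u)\e^{2|z|}$. Put $h(u)=\phi_u'(\xi(u))$. By \eqref{factor} and Taylor's formula,
$$
|\Phi-\Phi^{(p)}|\ll\frac{|\widehat h(p)|}{\sqrt p}+\frac{y^{1/4}}p\int g_1\qquad(y_l<p\leqslant y_j).
$$
By Lemma \ref{sieve}, the sum of the squares is $\ll(j-l)[g_1]_l^2$. Now apply Lemma \ref{efron}.
\end{proof}

We shall use this lemma conditionally on $\F_l$, with $\F_l$-measurable functions $\phi_u$.

Next we study the random walk $\log m_j(u)$ under $\Q_u$. Its increments $\eta_j=\xi_j-\log2$ are independent, and have bounded exponential moments of every order by \eqref{subg}. Under $\Q_u$, the variable $\log(1+X_p)$ has mean $\frac12\E X_p^2+O(p^{-3/2})$ and variance $\E X_p^2+O(p^{-3/2})$. Up to $O(p^{-3/2})$, the quantity $\frac12\E X_p^2$ is $1/p$ in the Steinhaus case and $(1+\Re(u(p)^2))/p$ in the Rademacher case, provided $p>Q$. Hence, by the Siegel--Walfisz theorem, for $j>j_0$ we have
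$$
d_j:=\E^u\eta_j=\beta_j+O(2^{-j}),\qquad \E^u(\eta_j-d_j)^2=2\log2+2\beta_j+O(2^{-j}).
$$
Here $\beta_j=\int_{2^{j-1}}^{2^j}\cos(2tz)\dd z/z$ if $f$ is Rademacher and $\chi^2$ is principal, and $\beta_j=0$ otherwise. So the variances are $\asymp1$. Since $\beta_j\ll1/(2^j|t|)$, and $0\leqslant\beta_j\leqslant\log2$ when $2^j|t|\leqslant1/2$, we get
\begin{equation}\label{drift}
\sum_{j>j_0}d_j^-\ll1,\qquad\sum_{j>j_0}d_j^+\leqslant\log^+\frac1{|t|}+O(1),\qquad d_j\ll2^{-j}\ \text{ if }|t|\geqslant\tfrac12 .
\end{equation}

\begin{lemma}\label{walk}
Let $b\geqslant j_0$ and $m_b(u)\leqslant\lambda$. Let $\sigma=\sigma(u)$ be the first $j>b$ with $m_j(u)>\lambda$. For $k\geqslant1$, $N\geqslant b$ and $s=1/(2\sqrt N)$,
\begin{align}
\E_b^u\sum_{b\leqslant j\leqslant\sigma\wedge N}(m_j/\lambda)^{1/2}&\ll\min\big\{1,\ (1+|t|^{-1/2})(m_b/\lambda)^s\big\},\label{green}\\
\Q_u[\sigma>b+k\mid\F_b]&\ll\big(1+\log(\lambda/m_b)\big)/\sqrt k.\label{ballot}
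\end{align}
\end{lemma}
\begin{proof}
All expectations in this proof are $\E^u_b$. Put
$$
Y_j=(m_j/\lambda)^{1/2}\exp\Big(\frac12\sum_{b<i\leqslant j}d_i^-\Big)\asymp(m_j/\lambda)^{1/2},\qquad\Gamma=\E\sum_{b\leqslant j<\sigma\wedge N}Y_j.
$$
The ratios $Y_{j+1}/Y_j$ are independent, with mean at least $1+c$ and bounded second moment. Hence $c\Gamma\leqslant\E Y_{\sigma\wedge N}$. As $Y_j\ll1$ for $j<\sigma$, we have for large $R$
$$
\E[Y_{\sigma\wedge N};Y_{\sigma\wedge N}>R]\leqslant R^{-1}\E\sum_{b\leqslant j<\sigma\wedge N}Y_{j+1}^2\ll\Gamma/R.
$$
Taking $R$ to be a large constant gives $\Gamma+\E Y_{\sigma\wedge N}\ll\E\min(1,Y_{\sigma\wedge N})$. The right side is at most $1$. Since $Y_j^{2s}$ is a submartingale, it is also at most
$$
\E Y_N^{2s}\leqslant(m_b/\lambda)^s\exp\Big(s\sum_id_i^++O(s^2N)\Big).
$$
With \eqref{drift}, this proves \eqref{green}.

For \eqref{ballot}, by \eqref{drift} we may replace $\eta_j$ by $\eta_j-d_j$, after multiplying $\lambda$ by a constant. The argument above still applies, and $V_j=\log(\lambda/m_j)$ is now a martingale. Optional stopping and \eqref{green} give $\E[V_{b+k}^+;\sigma>b+k]\leqslant V_b+O(1)$. Both $V_{b+k}^+$ and $\one_{\sigma>b+k}$ are nonincreasing in each increment. So, by Harris's inequality, the left side is at least $\E V_{b+k}^+$ times the probability in \eqref{ballot}. Finally, $\E V_{b+k}^+\gg\sqrt k$, by comparing the second and fourth moments of $V_{b+k}-V_b$.
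\end{proof}

For $u=(\chi,t)$, let $2^i\omega_i(u)$ be the supremum of the length of the gradient of $(\alpha,t')\mapsto\xi_i^\alpha(\chi,t')$ on the square $|\alpha|,|t'-t|\leqslant2^{-i}$. Put
$$
G_j(u):=1+\sum_{3\leqslant i\leqslant j}2^{i-j}\omega_i(u).
$$
For every $i\leqslant j$, the function $\log Z_i^\alpha(\chi,t')$ is then $2^jG_j(u)$-Lipschitz on the square $|\alpha|,|t'-t|\leqslant2^{-j}$.

\begin{lemma}\label{reg}
Under $\PP$ and under $\Q_u$, the norms $\|\omega_i(u)\|_k$ and $\|G_j(u)\|_k$ are $\ll\sqrt k$ for $k\geqslant1$. For each fixed $A$ there is $C$ such that the event
$$
\mathcal R:=\{G_j(u)\leqslant C\sqrt j\ \text{ for all }j\geqslant j_0,\ u\in B\}
$$
has probability $1-O(\e^{-Aj_0})$.
\end{lemma}
\begin{proof}
The gradient is $\ll2^i+|\sum_{p\in\mathcal P_i}f(p)\chi(p)p^{-1/2-\alpha-it'}\log p|$. Cauchy's formula on a circle of radius $2^{1-i}$ and Khinchine's inequality give the bound for $\omega_i$ under $\PP$. Since $\omega_i$ depends only on the primes of $\mathcal P_i$, the bound under $\Q_u$ follows from Cauchy--Schwarz and \eqref{subg}. The bound for $G_j$ follows by summation. Finally, $\sup_B\max_{i\leqslant j}\omega_i$ is at most a maximum of $\e^{O(j)}$ such subgaussian variables, and a union bound gives the last assertion.
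\end{proof}

\begin{lemma}\label{occ}
Let $b\geqslant j_0$. Let $\Omega\subset B$ be $\F_b$-measurable with $m_b\leqslant\lambda$ on $\Omega$, and let $\sigma$ be as in Lemma \ref{walk}. Put $\mu=\mu_b(\Omega)$ and
\begin{gather*}
A:=\sum_{j\geqslant b}\int_{\Omega\cap\{\sigma\geqslant j\}}\Big(\frac{m_j}\lambda\Big)^{1/2}\dd\mu_j,\qquad
\M_j:=\int_\Omega Z_{j\wedge\sigma}w\dd u,\\
D_j:=\int_{\Omega\cap\{\sigma>j\}}\Big(1+\log\frac\lambda{m_j}\Big)\dd\mu_j.
\end{gather*}
Then, for $k\geqslant1$,
$$
\E_bA^k\ll_k\mu(\mu+\lambda)^{k-1},\qquad\E_b\sup_j\M_j^2\ll\mu(\mu+\lambda),\qquad\E_b\sup_jD_j^2\ll D_b(D_b+\lambda).
$$
\end{lemma}
\begin{proof}
We condition on $\F_b$, and by monotone convergence we may work up to a finite time. Let $a_j$ be the $j$-th term of $A$, let $a_j'$ be its part with $\sigma>j$, and put $A'=\sum_ja_j'$ and $A'_j=\sum_{i\leqslant j}a_i'$. By \eqref{green}, $\E A\ll\mu$ and $\E_j\sum_{i\geqslant j}a_i'\ll\M_j$. We now use Garsia's argument \cite{Garsia}. For $k\geqslant2$,
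$$
\E A'^k\leqslant k\,\E\sum_j\big(A_j'^{\,k-1}-A_{j-1}'^{\,k-1}\big)\sum_{i\geqslant j}a_i'\ll_k\E\big[A'^{\,k-1}\sup_j\M_j\big].
$$
So $\|A'\|_k\ll_k\|\sup\M_j\|_k$. Apply Lemma \ref{conc} to the martingale difference $\M_{j+1}-\M_j$, with $g\ll Z_jw\one_{\Omega\cap\{\sigma>j\}}$. Here
$$
[g]_j^2\ll\int_{\Omega\cap\{\sigma>j\}}m_j\dd\mu_j\leqslant\lambda a_j'.
$$
Lemma \ref{rosen} therefore gives
$$
\E A'^k\ll_k\E\sup_j\M_j^k\ll_k\mu^k+\lambda^{k/2}\E A'^{\,k/2}.
$$
The case $k=2$ is the bound for $\M$. By induction, $\E A'^k\ll_k\mu(\mu+\lambda)^{k-1}$ when $k$ is a power of $2$. Next, $\E_ja_{j+1}^k\ll_ka_j'^{\,k}$ by Minkowski's inequality and \eqref{subg}. Applying Lemma \ref{rosen} to $a_{j+1}-\E_ja_{j+1}$, we get $\|A\|_k\ll_k\|A'\|_k$. H\"older's inequality gives the remaining values of $k$.

Put $V_j=C+\log(\lambda/m_j)-\sum_{b<i\leqslant j}d_i^-$, with $C$ so large that $V_j\geqslant1+\log(\lambda/m_j)$. This is a supermartingale under $\Q_u$. So $\widetilde D_j=\int_\Omega V_{j\wedge\sigma}Z_{j\wedge\sigma}w\dd u$ is a supermartingale under $\PP$, with $\widetilde D_b\ll D_b$. Lemma \ref{conc} applies to its increments with $g\ll V_jZ_jw\one_{\Omega\cap\{\sigma>j\}}$. Again $[g]_j^2\ll\lambda a_j'$, because $m_jV_j^2\ll(\lambda m_j)^{1/2}$ for $j<\sigma$. Hence $\widetilde D_j$ is at most $\widetilde D_b$ plus a martingale whose supremum has second moment $\ll\lambda\mu$. Since $V_\sigma\geqslant-2(m_\sigma/\lambda)^{1/2}$, we have $D_j\leqslant\widetilde D_j+2A$. As $\mu\leqslant D_b$, the last bound follows.
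\end{proof}

Let $\sigma_\lambda(u)$ be the first $j\geqslant j_0$ with $m_j(u)>\lambda$. A \textit{$\lambda$-cluster} is a cell, of some generation $j$, that contains a point with $\sigma_\lambda(u)=j$.

\begin{lemma}\label{count}
Let $j_0\leqslant N\leqslant\infty$, and let $R_\lambda$ be the number of $\lambda$-clusters of generation at most $N$. Put $\gamma=\min\{1,\sup_u\E^um_{j_0}(u)/\lambda\}$. For $k\geqslant1$,
$$
\E R_\lambda+\E[R_\lambda^k;\mu_{j_0}(B)\leqslant\lambda]\ll_k\gamma^{1/(4\sqrt N)}\,W/\lambda.
$$
\end{lemma}
\begin{proof}
Put $\sigma=\sigma_{\e\lambda}$, $h_j=\min(1,m_j/\lambda)^{1/2}$, $s=1/(2\sqrt N)$ and
$$
A_r=\sum_{j_0\leqslant j\leqslant N}\int_{\{\sigma\geqslant j\}}G_j^rh_j\dd\mu_j .
$$
Let $\cc$ be a cluster of generation $j$, let $u_0\in\cc$ satisfy $\sigma_\lambda(u_0)=j$, and put $G=\inf_\cc G_j$. On a subinterval of $\cc$ of length $2^{-j}/G$ containing $u_0$, each $m_i$ with $i\leqslant j$ is within a factor $\e$ of $m_i(u_0)$. There we have $\sigma\geqslant j$ and $m_j>\lambda/\e$. So $\cc$ contributes $\gg\lambda$ to $A_1$, and $R_\lambda\ll A_1/\lambda$.

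We claim that $\E A_r\ll_r\gamma^sW$. Since $G_j\geqslant1$, we may take $r$ large. We have $G_j^r\ll_r1+\sum_{i\leqslant j}2^{(i-j)r/2}\omega_i^r$ and $h_j\leqslant h_{j-1}\e^{|\eta_j|}$. With $C$ independent of $r$, independence and Lemma \ref{reg} give
$$
\E^u[\omega_i^rh_j\one_{\sigma\geqslant j}]\ll_r
\begin{cases}
C^{j-i}\,\E^u[h_{i-1}\one_{\sigma\geqslant i}]&(j_0<i\leqslant j),\\
C^{j-j_0}(\E^uh_{j_0}^2)^{1/2}\leqslant C^{j-j_0}\gamma^{1/2}&(i\leqslant j_0).
\end{cases}
$$
If $2^{r/2}>2C$, we may sum over $i$ and $j$. By \eqref{green} and Jensen's inequality,
$$
\E^u\sum_{j_0\leqslant j\leqslant\sigma\wedge N}G_j^rh_j\ll_r\gamma^{1/2}+\E^u\sum_{j_0\leqslant j\leqslant\sigma\wedge N}h_j\ll(1+|t|^{-1/2})\gamma^s.
$$
Integrating against $w\dd u$ proves the claim, and hence the bound for $\E R_\lambda$.

By Lemma \ref{occ}, applied to the set $\{m_{j_0}\leqslant\e\lambda\}$, we have $\E[A_0^{2k-1};\mu_{j_0}(B)\leqslant\lambda]\ll_kW\lambda^{2k-2}$. H\"older's inequality gives $A_1^k\leqslant A_0^{k-1/2}A_{2k}^{1/2}$, and we conclude by Cauchy--Schwarz.
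\end{proof}

\section{Reduction of the problem}
Let $q\geqslant1$ and $T\in\{1,2,4,\dots\}$. Let $B=B(q,T)$ be the product of the set of all characters modulo $q$ with $I=[-T,T)\setminus[-T/2,T/2)$, or with $I=[-1,1)$ if $T=1$. We take the constant weight $w\asymp1/(\varphi(q)T)$ for which $W=1$. For $\Omega\subset B$ and $\alpha=-2^{-j}$, put
$$
S_j(\Omega):=\frac{\sqrt{qT}}{\varphi(q)}\max_{(a,q)=1}\ \sup_{z\geqslant0}\ \e^{-z/2^{j+1}}\bigg|\int_\Omega(F_j^\alpha-F_{j-1}^\alpha)(u)\frac{\overline\chi(a)\e^{itz}}{1/2+\alpha+it}\dd u\bigg|.
$$
This is subadditive on disjoint sets. The upper bound rests on the following maximal inequality.

\begin{prop}\label{weak}
Let $\delta>0$ be sufficiently small, and let $j_*$ be an integer that is large in terms of $\delta$. Let $K\geqslant\sqrt{qT}$, $j_0=j_*+\lceil\delta\log K\rceil$ and $1\leqslant N\leqslant\infty$. With constants depending only on $\delta$ and $j_*$,
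$$
\PP\big[S_j(B)>CK^{1/2}j^{1/4}\text{ for some }2j_0\leqslant j\leqslant N\big]\ll\frac1K\Big(K^{-c/\sqrt N}+\frac1{(\log2K)^2}\Big).
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(i), assuming Proposition \ref{weak}]
Replacing $\psi(k)$ by $\min\{\psi(k),(1+k)^2\}$, we may assume that $\psi(k)\leqslant(1+k)^2$.

\smallskip
\textit{Reduced classes.} Let $g=(a,q)$. In both models, $n\mapsto f(gn)$ is the convolution of $f$ with a function bounded by $1$ and supported on the integers $d\mid g^\infty$. Hence
$$
|M_f(x;q,a)|\leqslant\sum_{d\mid g^\infty}\ \max_{(a',q/g)=1}\Big|M_f\Big(\frac x{gd};\frac qg,a'\Big)\Big|.
$$
We have $\sum_{d\mid g^\infty}(gd)^{-1/2}\leqslant\prod_{p\mid g}(\sqrt p-1)^{-1}\ll1$. So it suffices to treat $(a,q)=1$ and large $x$.

\smallskip
\textit{Test points.} Let $X/2<x\leqslant X$, with $X$ a power of $2$, and put $L=\log X$. Consider a set $\mathcal N$ of $O(X/Y)$ integers in $[1,X]$. Split each initial segment of $\mathcal N$ into dyadic blocks. Lemma \ref{hyper} and Cauchy--Schwarz give
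$$
\E\max_y\Big|\sum_{n\in\mathcal N,\ n\leqslant y}f(n)\Big|^{16}\ll L^{16}\Big(\sum_{n\in\mathcal N}\tau_{15}(n)\Big)^8\ll X^8Y^{-4}L^{A}
$$
for an absolute $A$. So this maximum exceeds $\sqrt X$ with probability $\ll Y^{-4}L^A$. Put $Q_1=\lceil L^{A+2}\rceil$. We apply this to each class modulo $q$ with $Q_1<q\leqslant X$, taking $Y=q$. For $q\leqslant Q_1$ we take $Y=Q_1$, and apply it to the part of each class lying between consecutive test points $iX/Q_1$. We also apply it to the part of each class with $P(n)\leqslant y_{j_1}$, where $j_1$ is maximal with $2^{j_1}\leqslant\sqrt L$. This part has $\ll X\e^{-c\sqrt L}$ elements, by Rankin's method.

The total probability is $O(L^{-2})$, which is summable over $X$. Moduli $q>X$ are trivial. By the Borel--Cantelli lemma, we may therefore assume that $q\leqslant Q_1$, replace $x$ by a test point in $[X/3,X]$, and keep only the $n$ with $P(n)\in\mathcal P_j$, where $\sqrt L<2^j<2L$.

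\smallskip
\textit{Perron's formula.} For each such $j$ we use Perron's formula on the line $\Re s=1/2+\alpha$, truncated at a power of two $T_1\asymp Q_1^{10}$. The error is a linear form in the $f(n)$ with $P(n)\leqslant y_j$. Its coefficients are deterministic, and are
$$
\ll(x/n)^{1/2+\alpha}\min\{1,(T_1|\log(x/n)|)^{-1}\}.
$$
Splitting at $|\log(x/n)|=T_1^{-1/2}$, we see that its mean square is $\ll XT_1^{-1/2}$. There are $O(Q_1^3L)$ choices of $x,q,a,j$. So almost surely, for large $X$, all these errors are at most $\sqrt X/L$. Expanding the congruence in characters, we get
\begin{equation}\label{perron}
\frac{|M_f(x;q,a)|}{\sqrt X}\ll1+\sum_{\sqrt L<2^j<2L}\e^{-L/2^{j+1}}\sum_{T\leqslant T_1}\frac{S_j(B(q,T))}{\sqrt{qT}}.
\end{equation}

\textit{Summation over the moduli.} Let $\Lambda\geqslant1$. For all $q$ and $T$, apply Proposition \ref{weak} with $K=\Lambda q\sqrt T\,\psi(\log q)$ and $N=\infty$. Apply it also with $K=\Lambda q\sqrt T\,\psi(\sqrt N/2)$, for every power of two $N$. The total exceptional probability is
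$$
\ll\frac1\Lambda\sum_q\frac1{q\,\psi(\log q)}+\frac1\Lambda\sum_N\frac{\sqrt N}{\psi(\sqrt N/2)}\ll\frac1\Lambda.
$$
So almost surely there is an integer $\Lambda$ for which none of the exceptional events occurs. Choose $N$ with $2\log_2x\leqslant N<4\log_2x$. For the terms of \eqref{perron} we have $j\asymp\log L$ and $\log K\leqslant\log\Lambda+O(\log L)$. Thus $2j_0\leqslant j\leqslant N$ if $\delta$ is small and $X$ is large. Using the smaller of the two values of $K$, we obtain
$$
\frac{S_j(B(q,T))}{\sqrt{qT}}\ll_\Lambda T^{-1/4}(\log_2x)^{1/4}\psi\big(\min\{\log q,\sqrt{\log_2x}\}\big)^{1/2}.
$$
The remaining sums over $T$ and $j$ in \eqref{perron} are bounded, and \eqref{upper} follows.
\end{proof}

\section{Upper bound of $S_j(B)$}
We keep the setting of Proposition \ref{weak}. Then $B$ is a family with $C_0=2/\delta$, and $\log K\ll j_0$. Throughout this section,
$$
j\geqslant2j_0,\qquad\alpha=-2^{-j},\qquad l=l(j):=j-\lceil\sqrt{\log j}\rceil .
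$$

\subsection{Revealing the primes by batches}
Take $H=j^2$ batches. For $0\leqslant r\leqslant H$, let $F^{(r)}$ be $F_{j-1}^\alpha$ times the Euler factors of the first $r$ batches. For an $\F_l$-measurable set $\Omega\subset B$, put
$$
\mathcal E_r:=\int_\Omega\frac{|F^{(r)}|^2}{\E|F^{(r)}|^2}\,w\dd u .
$$
This is a martingale in $r$, with final value $\int_\Omega Z_j^\alpha w\dd u$.

\begin{lemma}\label{gauss}
Let $v>0$ be $\F_l$-measurable, and let $k$ be an integer with $\log j\leqslant k\ll j$. Assume that $k\geqslant j$, or that $\Omega$ lies in one cell of generation at least $j-k$. Then
$$
\PP_l\big[S_j(\Omega)>C\sqrt{kv},\ \max_r\mathcal E_r\leqslant v\big]\leqslant\e^{-10k}.
$$
\end{lemma}
\begin{proof}
Condition on $\F_l$. For a function $h$ on $\Omega$ with $|h|\leqslant1$, put
$$
g_r=\one_{\mathcal E_{r-1}\leqslant v}\,\one_\Omega\,\frac{\sqrt{qT}}{\varphi(q)}\,\frac{hF^{(r-1)}}{1/2+\alpha+it},\qquad
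\Delta_r=\sum_{d>1}\frac{f(d)\widehat g_r(d)}{d^{1/2+\alpha}},\qquad \mathcal L(h)=\sum_{r=1}^H\Delta_r,
$$
where $d$ is composed of primes of $\mathcal P_{j,r}$. The $\Delta_r$ are martingale differences. Since $\E|F^{(r-1)}|^2\ll2^j\varphi(q)/q$, we have $2^{-j}\int|g_r|^2\ll v$. Apply Lemma \ref{hyper} conditionally on the earlier primes, and write $d=pd'$. Applying Lemma \ref{sieve} to $g_r(u)u(d')$, we get
$$
\|\Delta_r\|_{2k}^2\ll\sum_{d'}\frac{\tau_{2k-1}(d')}{d'^{\,1+2\alpha}}\ k\sum_{p\in\mathcal P_{j,r}}\frac{|\widehat g_r(pd')|^2}p\ll\e^{O(k/H)}\frac{kv}H\ll\frac{kv}H.
$$
In the same way, the conditional variance of $\Delta_r$ is $\ll v/H$. By Lemma \ref{rosen},
\begin{equation}\label{Lh}
\|\mathcal L(h)\|_{2k}\ll\sqrt{kv}+kH^{1/(2k)}\sqrt{kv/H}\ll\sqrt{kv}.
\end{equation}

Choose $t_0$ such that $|t-t_0|\leqslant\beta$ on $\Omega$, where $\beta=T$ if $k\geqslant j$, and $\beta=2^{k-j}$ otherwise. Put $h_{a,z}=\overline\chi(a)\e^{i(t-t_0)z}$. When $\max_r\mathcal E_r\leqslant v$, we have
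$$
S_j(\Omega)=\max_a\sup_{z\geqslant0}\e^{-z/2^{j+1}}|\mathcal L(h_{a,z})|.
$$
Apply \eqref{Lh} to $h_{a,z}$ and to $\beta^{-1}\partial_zh_{a,z}$. We see that the supremum of $|\mathcal L(h_{a,z})|$ over a $z$-interval of length $1/\beta$ has $L^{2k}$-norm $\ll\sqrt{kv}$. Now sum the $2k$-th powers, with their exponential weights, over these intervals and over $a$. If $k\geqslant j$, this costs a factor $\ll qT2^j=\e^{O(k)}$. If $k<j$, then $\chi$ is constant on $\Omega$, so $a$ plays no role, and the factor is $\ll2^k$. Markov's inequality completes the proof.
\end{proof}

Put $B_j^*:=\{u\in B:G_l(u)\leqslant2^{j-l}\}$. This set is $\F_l$-measurable, and $Z_l^\alpha\leqslant\e Z_l$ on it.

\begin{lemma}\label{piece}
Let $1\leqslant\rho\leqslant K$, and let $\Omega\subset B_j^*$, $v$ and $k\geqslant\log(j\rho)$ be as in Lemma \ref{gauss}. Assume that $\mu_l(\Omega)\ll v$, and that $\mu_l(\Omega\cap\cc)\ll v(j\rho)^{-1/1000}$ for each cell $\cc$ of generation $l$. Then
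$$
\PP_l\big[S_j(\Omega)>C\sqrt{kv}\big]\ll(j\rho)^{-10}.
$$
\end{lemma}
\begin{proof}
We have $\E_l\mathcal E_H\ll v$ and $[Z_l^\alpha w\one_\Omega]_l\ll v(j\rho)^{-1/2000}$. For each fixed $n$, Lemma \ref{conc} gives, conditionally on $\F_l$,
$$
\|\mathcal E_H-\E_l\mathcal E_H\|_n\ll\e^{Cn\sqrt{\log j}}\,v(j\rho)^{-1/2000}\ll_nv(j\rho)^{-1/4000}.
$$
Take $n=40000$. By Doob's inequality, $\max_r\mathcal E_r\ll v$ outside an event of probability $O((j\rho)^{-10})$. Now use Lemma \ref{gauss}.
\end{proof}

\subsection{Bounding the contribution of one cluster}
Put $\kappa=1/100$. Let $\mathcal C$ be a cell of generation $b\geqslant j_0$, or let $\mathcal C=B$ and $b=j_0$. Define
$$
U_i(\lambda):=\{u\in\mathcal C:m_{i'}(u)\leqslant\lambda\text{ for }b\leqslant i'\leqslant i\},\qquad
D_i:=\int_{U_i(\e\lambda)}\Big(1+\log\frac{\e\lambda}{m_i}\Big)\dd\mu_i .
$$
When $\mathcal C$ is a cell we always have $D_b\leqslant\e\lambda$, because $z(1+\log(1/z))\leqslant1$ on $(0,1]$.

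\begin{prop}\label{cluster}
Assume that $D_b\ll\lambda$, and let $1\leqslant\rho\leqslant K$. For each $j\geqslant2j_0$ with $l(j)\geqslant b$, let $\Omega_j\subset U_l(\lambda)\cap B_j^*$ be $\F_l$-measurable. Then
$$
\PP_b\big[\mathcal R\text{ holds and }S_j(\Omega_j)>C(\rho\lambda\log2\rho)^{1/2}j^{1/4}\text{ for some }j\big]\ll\rho^{-1-\kappa}.
$$
\end{prop}
\begin{proof}
Condition on $\F_b$ and put $\Psi=\rho\lambda$. For each $j$ we shall apply Lemma \ref{piece} to $O(j)$ sets. The resulting exceptional events have total probability $O(\rho^{-10})$, and we discard them.

By Lemma \ref{occ}, outside an event of probability $O(\rho^{-3/2})$,
\begin{equation}\label{Dbound}
\sup_iD_i\leqslant\Psi\rho^{-1/4}.
\end{equation}
Suppose first that $l-b<j^{1/4}$. Then $\mathcal C$ is a cell, since $l-j_0\geqslant j/4$. We have $\mu_l(\Omega_j)\leqslant D_l$. So Lemma \ref{piece}, with $v=\Psi j^{1/4}$ and $k=\lceil j^{1/4}+2\log(j\rho)\rceil$, gives the required bound.

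We group the other $j$ according to the power of two $N$ with $N\leqslant l-b<2N$. Thus $j^{1/4}/2\leqslant N\leqslant j$. Fix $N$ and put
$$
b_1=b+N/2,\qquad U=U_{b_1}(\e\lambda),\qquad\theta=\min\{\lambda,\Psi N^{-1/2-\kappa}\},\qquad h=\lceil N^{1/10}\rceil.
$$
By \eqref{ballot},
\begin{equation}\label{meanU}
\E\mu_{b_1}(U)\ll\lambda/\sqrt N.
\end{equation}
Let $\sigma'$ and $\sigma''$ be the first times $i\geqslant b_1$ at which $m_i$ exceeds $\theta$ and $\e\theta$ respectively. Let $A$ be the variable of Lemma \ref{occ} for the time $b_1$, the barrier $\e\theta$ and the set $U\cap\{\sigma''>b_1\}$. Then $\E A\ll\lambda/\sqrt N$. We call a point of $\Omega_j$ \textit{low} if $\sigma'>l$, \textit{old} if $\sigma'\leqslant l-h$, and \textit{young} otherwise.

\smallskip
\textit{Low points.} Let $\phi(z)=\min\{1,(1-z)^+\}$, and consider the martingale
$$
\Phi_i=\E_i\int_U\phi\Big(\max_{b_1\leqslant i'\leqslant b+N}\log\frac{m_{i'}}\theta\Big)Z_{(b+2N)\wedge\sigma''}\,w\dd u\qquad(b_1\leqslant i\leqslant b+2N).
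$$
The low points have $\mu_l$-measure at most $\Phi_l$. By \eqref{ballot} and \eqref{Dbound}, $\Phi_{b_1}\ll D_{b_1}/\sqrt N\leqslant\Psi/\sqrt N$.

Given $\F_i$, only the points with $\sigma''>i$ contribute to $\Phi_{i+1}-\Phi_i$. At such a point, the integrand of $\Phi_{i+1}$ is $Z_iw\e^{\xi_{i+1}}$ times a $1$-Lipschitz function of $\xi_{i+1}$ with values in $[0,1]$. Indeed, this function is the average of $\phi(\cdots)$ over the later increments, which are independent under $\Q_u$. So Lemma \ref{conc} gives
$$
\sum_i\E(\Phi_{i+1}-\Phi_i)^2\ll\sum_i\E\int_{U\cap\{\sigma''>i\}}m_i\dd\mu_i\ll\theta\,\E A\ll\frac{\theta\lambda}{\sqrt N}.
$$
By Doob's inequality, $\max_i\Phi_i\ll\Psi/\sqrt N$ outside an event of probability
$$
\ll\theta\lambda\sqrt N/\Psi^2=\min\{\sqrt N\rho^{-2},\ N^{-\kappa}\rho^{-1}\}.
$$
Splitting at $N=\rho$, we see that the sum of these probabilities over $N$ is $O(\rho^{-1-\kappa})$.

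Put $v=\Psi/\sqrt N$. The low points of a cell of generation $l$ have measure at most
$$
\theta=v\min\{\sqrt N/\rho,N^{-\kappa}\}\leqslant v(N\rho)^{-\kappa/2}\ll v(j\rho)^{-\kappa/8}.
$$
We apply Lemma \ref{piece} with $k=\lceil8N+2\log(j\rho)\rceil$. This is allowed, since $k\geqslant j-b$, and $k\geqslant j$ when $\mathcal C=B$. As $kv\ll\Psi\sqrt j\log2\rho$, the contribution is acceptable.

If $\theta=\lambda$, every point is low. So from now on $\theta=\Psi N^{-1/2-\kappa}<\lambda$. Then $N>\rho$ and $\lambda/\theta\leqslant N$. In particular, for each such $N$ we may discard events of probability $O(N^{-\kappa}/\rho)$.

\smallskip
\textit{Old points.} Let $\mathcal O$ be the set of $u\in U$ such that $\sigma'\leqslant b+2N$ and $m_i\leqslant\lambda$ for $\sigma'\leqslant i\leqslant\sigma'+h$. An old point is known at time $l$ to belong to $\mathcal O$. So the old points have $\mu_l$-measure at most $\E_l\,\mu_{b+3N}(\mathcal O)$. This is a martingale in $l$. By \eqref{meanU}, and \eqref{ballot} at time $\sigma'$, its mean is $\ll\lambda(\log N)/\sqrt{Nh}$. By Doob's inequality, it stays below $vN^{-\kappa}$ outside an event of probability $O(N^{-\kappa}/\rho)$. Lemma \ref{piece} now applies with the same $v$ and $k$ as before.

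\smallskip
\textit{Young points.} By \eqref{meanU} and the inequalities of Doob and Markov, we may assume that
$$
\sup_{i\geqslant b_1}\mu_i(U)+A\leqslant\Psi N^{-1/2+\kappa}=\theta N^{2\kappa}.
$$
Let $u_0$ be young, and put $i=\sigma'(u_0)$, so that $i>l-h>b_1$. On $\mathcal R$, the cell of generation $i$ containing $u_0$ has a subinterval of length $\gg2^{-i}/\sqrt j$ on which every $m_{i'}$ with $i'\leqslant i$ is within a factor $\e$ of $m_{i'}(u_0)$. This interval lies in $U$, and on it $\sigma''\geqslant i$ and $m_i>\theta/\e$. So it contributes $\gg\theta/\sqrt j$ to $A$. Hence the young points lie in $R\ll N^{2\kappa}\sqrt j$ cells of generation $l-h$.

Apply Lemma \ref{piece} to the young points of each of these cells. We take $v$ to be $N^\kappa$ times their $\mu_l$-measure, and $k=\lceil h+2\log(j\rho)\rceil\ll h$. By Cauchy--Schwarz, the total contribution is
$$
\ll\big(R\,hN^\kappa\mu_l(U)\big)^{1/2}\ll\big(\Psi\sqrt j\,N^{4\kappa+1/10-1/2}\big)^{1/2}\leqslant\Psi^{1/2}j^{1/4}.\qedhere
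$$
\end{proof}

\subsection{Proof of Proposition \ref{weak}}
We may assume that $K$ is large and that $N\geqslant2j_0$. By Lemma \ref{reg}, we can arrange that $\mathcal R$ fails with probability $O(K^{-2})$. Put $\lambda_0=K^{\kappa/10}$. By \eqref{subg}, $\E\mu_{j_0}(B)^r\leqslant\e^{Cr^2j_0}$ and $\E^um_{j_0}\ll\e^{Cj_0}$, with $C$ absolute. Choosing first $r$ large and then $\delta$ small, we get
$$
\PP[\mu_{j_0}(B)>\lambda_0^{1/2}]\ll K^{-2},\qquad\E^um_{j_0}\ll\lambda_0^{1/2}.
$$
So we may assume that $\mathcal R$ holds and that $\mu_{j_0}(B)\leqslant\lambda_0^{1/2}$.

First take $\Omega=B\setminus B_j^*$. By Lemma \ref{reg},
$$
\E\mathcal E_H\leqslant\sup_u\E^u[\e^{G_l};G_l>2^{j-l}]\ll j^{-10}.
$$
Use Doob's inequality and Lemma \ref{gauss}, with $v=K/j$ and $k=j+\lceil\log K\rceil$. We find that $S_j(B\setminus B_j^*)\ll\sqrt K$ for all $j\geqslant2j_0$, outside an event of probability $\ll K^{-1}(\log K)^{-2}$.

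Next we split $B_j^*$ into its intersections with the sets
$$
\{\sigma_{\lambda_0}>l\}\qquad\text{and}\qquad\{\sigma_\lambda\leqslant l<\sigma_{\e\lambda}\}\quad(\lambda=\lambda_0,\ \e\lambda_0,\ \e^2\lambda_0,\dots).
$$
For $\lambda\leqslant K$ we use Proposition \ref{cluster} with $\rho=(K/\lambda)^{1-\kappa/2}$. With the barrier $\lambda$ or $\e\lambda$, it gives
\begin{equation}\label{level}
S_j(\Omega_j)\ll(\lambda/K)^{\kappa/5}K^{1/2}j^{1/4}\quad\text{for all }j,
\end{equation}
outside an event of conditional probability $O((\lambda/K)^{1+\kappa/3})$.

For the first set, take $\mathcal C=B$ and $\lambda=\lambda_0$. Since $z\log(1/z)\leqslant1$, we have $D_{j_0}\ll j_0(1+\mu_{j_0}(B))\ll\lambda_0$. So \eqref{level} holds outside an event of probability $O(K^{-1-\kappa/5})$.

For the other sets, Lemma \ref{count} gives
$$
\E[R_\lambda^k;\mu_{j_0}(B)\leqslant\lambda]\ll_kK^{-c/\sqrt N}/\lambda\qquad(\lambda\geqslant\lambda_0).
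$$
Use this at the first level $\lambda>K$. It shows that all the sets with $\lambda>K$ are empty for $j\leqslant N$, outside an event of probability $O(K^{-1-c/\sqrt N})$.

Now let $\lambda\leqslant K$. The set of level $\lambda$ is the disjoint union, over the $\lambda$-clusters $\cc$ of generation $b\leqslant l$, of the sets $\cc\cap\{\sigma_\lambda=b,\ \sigma_{\e\lambda}>l\}$. Whether $\cc$ is a cluster is known at time $b$. So we may apply Proposition \ref{cluster} with $\mathcal C=\cc$ and the barrier $\e\lambda$. The probability that \eqref{level} fails for some cluster of generation at most $N$, or that $R_\lambda>(K/\lambda)^{\kappa/10}$, is
$$
\ll\Big(\frac\lambda K\Big)^{1+\kappa/3}\E R_\lambda+\Big(\frac\lambda K\Big)^2\E[R_\lambda^{20/\kappa};\mu_{j_0}(B)\leqslant\lambda]\ll\Big(\frac\lambda K\Big)^{\kappa/3}K^{-1-c/\sqrt N}.
$$
Outside this event, the level $\lambda$ contributes $\ll(\lambda/K)^{\kappa/10}K^{1/2}j^{1/4}$ to $S_j(B)$. Both sums over $\lambda\leqslant K$ are geometric, and the proposition follows.\hfill$\square$

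\section{Lower bound}
\subsection{Setting up the family}
Assume that $\sum1/\psi(k)=\infty$. Let $N$ run over the large powers of two. Then $\sum_N\sqrt N/\psi(2\sqrt N)=\infty$, so we can choose $\Psi=\Psi_N\geqslant\sqrt N$ with
\begin{equation}\label{Psi}
\Psi_N/\psi(2\sqrt N)\to\infty,\qquad\sum_N\sqrt N/\Psi_N=\infty .
\end{equation}
We discard the $N$ with $\Psi_N>N$. The series still diverges.

Let $\mathcal X$ be the set of primitive characters with conductor $q\in(\e^{\sqrt N},\e^{2\sqrt N}]$. Take
$$
I=[1/2,1),\qquad w(\chi)=\frac1{q\varphi(q)\Psi},\qquad j_0=\lceil\delta\sqrt N\rceil,
$$
where $\delta$ is a small absolute constant. This defines a family $B=B_N$. There are $\sim cz^2$ primitive characters of conductor at most $z$, so $W=W_N\asymp\sqrt N/\Psi$. Also $N^{-1/2}\ll W\leqslant1$.

\begin{lemma}\label{initial}
We have $\E\mu_{j_0}(B)^2\ll W^2$.
\end{lemma}
\begin{proof}
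Put $y=y_{j_0}$. By Minkowski's inequality, it suffices to show that, for fixed $q$ and $t$, the mean of $\E[Z_{j_0}(\chi,t)Z_{j_0}(\chi',t)]$ over all $\chi,\chi'\bmod q$ is bounded. By \eqref{factor}, this expectation is
$$
\ll\exp\Big(2\Re\sum_{p\leqslant y}\frac{\chi\overline{\chi'}(p)+\chi\chi'(p)p^{-2it}}p\Big),
$$
the second term being absent in the Steinhaus case. By Cauchy--Schwarz, it is enough to bound the mean over $\chi$ of $\prod_{p\leqslant y}|1+z_p\chi(p)/p|^4$, for arbitrary $|z_p|\leqslant1$. By orthogonality, this mean is at most $\sum\tau_2(m)\tau_2(n)/(mn)$, where $m\equiv n\bmod q$ and $P(mn)\leqslant y$. The diagonal is bounded. For fixed $m$, the sum of $\tau_2(n)/n$ over the admissible $n>m$ is at most
$$
\Big(\sum_{P(n)\leqslant y}\frac{\tau_2(n)^2}{n^{1-1/\log y}}\Big)^{1/2}\Big(\sum_{\substack{n>q\\ n\equiv m\bmod q}}\frac1{n^{1+1/\log y}}\Big)^{1/2}\ll\frac{(\log y)^{5/2}}{\sqrt q}.
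$$
So the other terms contribute $\ll(\log y)^{9/2}/\sqrt q\ll1$.
\end{proof}

\subsection{Heavy cells occur infinitely often}
For $C_1\geqslant1$, call a cell $\cc$ of generation $b$ \textit{heavy} if $\mu_b(\cc\cap\{m_b\leqslant C_1\})\geqslant1/C_1$. Let $\mathcal A_N(C_1)\in\F_{2N}$ be the event that $B_N$ has a heavy cell of some generation $b\in(N,2N]$.

\begin{prop}\label{birth}
Almost surely, there is an integer $C_1$ such that $\mathcal A_N(C_1)$ occurs for infinitely many $N$.
\end{prop}
\begin{proof}
Put $B'=\{\sigma_W>N\}$, $\sigma=\sigma_1$ and
$$
Y=\int_{B'\cap\{\sigma\leqslant2N\}}Z_\sigma w\dd u .
$$
Apply Lemma \ref{occ} with the barriers $W$ and $1$, and use Lemma \ref{initial}. This gives
$$
\E\mu_N(B')^2\ll W^2,\qquad\E Y^2\ll W.
$$
We have $\E^u|\log Z_{j_0}|\ll j_0$, with an absolute constant. So, if $\delta$ is small, $-5\sqrt N\leqslant\log m_{j_0}\leqslant-\sqrt N$ with $\Q_u$-probability at least $1/2$. After time $j_0$ the walk has total drift $o(1)$, by \eqref{drift}, and its increments have variance $2\log2+o(1)$. Also $\log W\ll\log N$. The invariance principle for triangular arrays therefore gives $\Q_u[\sigma_W>N,\ \sigma\leqslant2N]\gg1$, uniformly in $u$. Hence $\E Y\gg W$.

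Remove from $Y$ the points with $m_\sigma>C_1$. By \eqref{green}, this lowers the mean by $O(C_1^{-1/2}W)$. Group the remaining points by their cell of generation $\sigma$, which is a $1$-cluster, and remove the groups that contribute less than $1/C_1$. By Lemma \ref{count}, this lowers the mean by $O(W/C_1)$. If $C_1$ is a large constant, what remains is a variable $Y'$ with $\E Y'\gg W$, and $Y'>0$ implies $\mathcal A_N(C_1)$.

We have $\E_NY'\leqslant\mu_N(B')$. So, by the Paley--Zygmund and Markov inequalities, with probability $\gg1$ we have both $\E_NY'\gg W$ and $\E_NY'^2\ll W$. In that case
$$
\PP_N[\mathcal A_N(C_1)]\geqslant(\E_NY')^2/\E_NY'^2\gg W_N.
$$
Now $\sum W_N=\infty$. By the reverse Fatou lemma, applied to the $W_N$-weighted proportion of the $N$ for which the last bound holds, the series $\sum_N\PP_N[\mathcal A_N(C_1)]$ diverges with positive probability. By L\'evy's conditional Borel--Cantelli lemma, the event of the proposition has positive probability.

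Deleting finitely many Euler factors changes every $Z_j(u)$ by a factor bounded above and below. So this event is a tail event, and it has probability $1$.
\end{proof}

\subsection{From a heavy cell to a large sum}
Fix $C_1$, on which the constants may now depend. Let $\cc$ be a heavy cell of generation $b\in(N,2N]$, with character $\chi$ of conductor $q$. Let $J\geqslant N$ be any integer, and put $l=b+J$, so that $J\leqslant l\leqslant3J$. For a small constant $\varepsilon>0$, put
$$
\theta=\e^{-\varepsilon\sqrt J},\qquad g(t)=2^l\min\{m_l(\chi,t),\theta\},\qquad\nu=\int_Ig(t)\dd t.
$$

\begin{lemma}\label{persist}
If $\varepsilon$ is small enough, then $\PP_b[\nu\geqslant c/\sqrt J]\geqslant c$.
\end{lemma}
\begin{proof}
The set $\Omega=\cc\cap\{1/(2C_1)\leqslant m_b\leqslant C_1\}$ has $\mu_b(\Omega)\asymp1$. Put $\lambda=\e C_1$ and $V_j=\log(\lambda/m_j)$, and let $\sigma$ be as in Lemma \ref{walk}. On $\Omega$ we have $1\leqslant V_b\ll1$. Since $V_\sigma<0$, optional stopping, \eqref{drift} and \eqref{ballot} give
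$$
\E_b^u[V_l;\sigma>l]\geqslant\tfrac12,\qquad\E_b^u[V_l^2;\sigma>l]\ll1+\E_b^u[\sigma\wedge l-b]\ll\sqrt J.
$$
By the second bound, the range $V_l>\sqrt J/\varepsilon$ contributes $O(\varepsilon)$ to the first expectation. By \eqref{ballot}, so does the range $V_l<2\varepsilon\sqrt J$. Let $\Omega'$ be the part of $\Omega$ where $\sigma>l$ and $2\varepsilon\sqrt J\leqslant V_l\leqslant\sqrt J/\varepsilon$. Then $\int_{\Omega'}V_l\dd\mu_l$ has conditional mean $\gg1$. Its conditional second moment is $\ll1$, by Lemma \ref{occ}. So it is $\gg1$ with probability $\gg1$. As $m_l\leqslant\theta$ on $\Omega'$, we then have $\nu\geqslant\mu_l(\Omega')\gg1/\sqrt J$.
\end{proof}

\begin{prop}\label{large}
On the $\F_l$-measurable event where $\nu\geqslant c/\sqrt J$ and
\begin{equation}\label{aux}
\sup_{t\in I}G_l(\chi,t)\leqslant J,\qquad\int_{\mathbb R}\frac{|F_l(\chi,t)|^2}{1+t^2}\dd t\leqslant\e^{4J},
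\end{equation}
with $\PP_l$-probability $\gg1$ there is an $x$ such that
\begin{equation}\label{goal}
J/2\leqslant\log_2x\leqslant4J,\qquad\max_a|M_f(x;q,a)|\gg\sqrt{x\Psi}\,J^{1/4}.
\end{equation}
\end{prop}
\begin{proof}
Condition on $\F_l$. For small constants $c_1,c_2$, put
$$
k=\lfloor c_1J\rfloor,\quad j=l+2k,\quad\alpha=2^{-l-k},\quad H=\lfloor\e^{c_2J}\rfloor,\quad z_n=nJ^22^l\quad(0\leqslant n\leqslant H).
$$
We take $c_2$ so small that $z_H\leqslant1/(2\alpha)$.

\smallskip
\textit{Step 1: the mass has small Fourier coefficients.} Put $Y_i(t)=Z_i^\alpha(\chi,t)/Z_l^\alpha(\chi,t)$. Let $\sigma(t)$ be the first $i>l$ with $2^{-i}gY_i>\theta^{1/2}$. Consider the martingales
$$
\M_i(z)=\int_Ig(t)Y_{i\wedge\sigma}(t)\cos(tz)\dd t\qquad(l\leqslant i\leqslant j).
$$
Let $r=c\sqrt J$, with $c$ small in terms of $\varepsilon$. Lemma \ref{conc} gives
$$
\|\M_{i+1}(z)-\M_i(z)\|_r\leqslant\e^{Cr}\theta^{1/4}\|\M_i(0)\|_r^{1/2}\leqslant\theta^{1/5}\|\M_i(0)\|_r^{1/2}.
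$$
Since $\nu\gg J^{-1/2}$, induction on $i$ gives $\|\M_i(0)\|_r\leqslant2\nu$. It follows that $\|\M_j(z)-\M_l(z)\|_r\leqslant\theta^{1/6}\nu$. So $|\M_j(z)-\M_l(z)|\leqslant\nu/10$ outside an event of probability $\e^{-cJ}$. If $c_2$ is small, this holds at all the $z_n$ with probability $1-o(1)$.

By \eqref{aux}, $|g'|\leqslant2^lJg$. Integration by parts gives $\M_l(z_n)\ll\nu/J$ for $n\geqslant1$.

Under the measure with density $Y_j(t)$, the increments $\xi_i^\alpha-\log2$ have bounded variance and mean at most $O(2^{-i})$. This follows from the computation leading to \eqref{drift}, whose nonnegative main terms are now multiplied by $p^{-2\alpha}\leqslant1$. By Kolmogorov's inequality, the stopped mass $\int_{\{\sigma\leqslant j\}}gY_\sigma$ has mean $\ll\nu c_1/\varepsilon^2$. If $c_1$ is small, it is at most $\nu/10$ with probability at least $9/10$. On all these events,
$$
\int_IgY_j(1-\cos tz_n)\dd t\geqslant\M_j(0)-\M_j(z_n)-\nu/5\geqslant\nu/2\qquad(1\leqslant n\leqslant H).
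$$
By \eqref{aux}, $Z_l^\alpha\asymp Z_l$ on $\{\chi\}\times I$, so $wZ_j^\alpha\gg gY_j$. Also $\E|F_j^\alpha|^2\asymp\varphi(q)/(q\alpha)$, the expectation here being unconditional. With $U:=\varphi(q)^2\Psi/\sqrt J$, we obtain
\begin{equation}\label{spread}
\int_I|F_j^\alpha(\chi,t)|^2|1-\e^{itz_n}|^2\dd t\gg U/\alpha\qquad(1\leqslant n\leqslant H).
\end{equation}

\textit{Step 2: many translates are far apart.} Put
$$
s(z)=\e^{-z/2}\sum_{\substack{n\leqslant\e^z\\ P(n)\leqslant y_j}}f(n)\chi(n).
$$
Its Laplace transform at $\alpha+it$ is $F_j^\alpha(\chi,t)/(1/2+\alpha+it)$. We have $|\e^{(\alpha+it)z_n}-\e^{(\alpha+it)z_{n'}}|\geqslant|\e^{itz_n}-\e^{itz_{n'}}|$. So \eqref{spread} and Plancherel's formula give, for $n\ne n'$,
$$
\int_{\mathbb R}|s(z+z_n)-s(z+z_{n'})|^2\e^{-2\alpha z}\dd z\gg U/\alpha.
$$
By \eqref{aux} and Markov's inequality, $\int|s|^2\leqslant\e^{6J}$ with probability $1-o(1)$. The range $z>2^{j-1}$ then contributes $\ll\exp(6J-2^k)$, which is negligible. The integrand vanishes for $z<-1/\alpha$. For $0\leqslant i<k$, put $L_i=2^i/\alpha\leqslant2^{j-1}$ and
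$$
\Delta_i(n,n')^2=\frac1{L_i}\int_{-\infty}^{L_i}|s(z+z_n)-s(z+z_{n'})|^2\dd z .
$$
Then $\sum_i2^i\e^{-2^i}\Delta_i(n,n')^2\gg U$. So there is a constant $c_3>0$ such that each pair $n\ne n'$ has $\Delta_i(n,n')\geqslant2c_32^i\sqrt U$ for some $i$.

Let $H_i$ be the largest size of a subset of $\{0,\dots,H\}$ whose mutual $\Delta_i$-distances are at least $c_32^i\sqrt U$. Such a subset is a net of that radius. The map sending $n$ to its nearest points in these $k$ nets is injective, so $\prod_iH_i\geqslant H$. We conclude that, with probability at least $1/2$, some $i$ satisfies
\begin{equation}\label{entropy}
\log H_i\geqslant2^{-i-1}\log H.
\end{equation}

\textit{Step 3: the large primes.} Fix $i$ and put $L=L_i$. The event that $i$ is the first index satisfying \eqref{entropy} depends only on the $f(p)$ with $p\leqslant\e^{2L}$. On this event, condition on all the $f(p)$ with $p\leqslant\e^{99L}$. Put $x_n=\exp(100L+z_n)$, so that $J/2\leqslant\log_2x_n\leqslant4J$. The friability condition in $s(z)$ is empty for $z\leqslant2L$. Hence
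$$
\frac1{\sqrt{x_n}}\sum_{m\leqslant x_n}f(m)\chi(m)=b_n+\sum_{p>\e^{99L}}\frac{f(p)\chi(p)}{\sqrt p}\,s(100L-\log p+z_n),
$$
where $b_n$ and the values of $s$ are fixed by the conditioning. The coefficients of the $f(p)$ are $O(\e^{-48L})$.

The function $|s(z+z_n)-s(z+z_{n'})|^2$ has total variation $O(\e^{2L})$ on $(-\infty,L]$. By the prime number theorem in short intervals \cite{Ingham}, the sum of $1/p$ is $\asymp\e^{-3L}/L$ when $\log p$ runs over a subinterval of $[99L,101L]$ of length $\e^{-3L}$. So the squared $\ell^2$-distance between two coefficient vectors is at least $c\Delta_i(n,n')^2-O(\e^{-L})$. Here $L\geqslant2^J$ and $U\geqslant J^{-1/2}$. We thus have $H_i$ vectors at mutual distances $\gg2^i\sqrt U$, to which Lemma \ref{sudakov} applies. By \eqref{entropy}, with probability $\gg1$,
$$
\max_n\frac1{\sqrt{x_n}}\Big|\sum_{m\leqslant x_n}f(m)\chi(m)\Big|\gg2^i\sqrt{U\log H_i}\gg\sqrt{UJ}=\varphi(q)\sqrt\Psi\,J^{1/4}.
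$$
Splitting the sum into the $\varphi(q)$ reduced classes gives \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{main}(ii)}
Choose any deterministic integers $J=J_N\geqslant N$. Let $\mathcal B_N$ be the event that \eqref{aux} fails for some $\chi\in\mathcal X$ and some $l\in[J,3J]$. By Lemma \ref{reg} and Markov's inequality, $\PP[\mathcal B_N]\ll\e^{-\sqrt N}$. So almost surely only finitely many $\mathcal B_N$ occur.

Fix $C_1$, and let $\mathcal D_N$ be the event that \eqref{goal} holds for some $x$ and some $q\leqslant\e^{2\sqrt N}$. If $B_N$ has a heavy cell of generation $b\in(N,2N]$, then Lemma \ref{persist} and Proposition \ref{large} give $\PP_b[\mathcal B_N\cup\mathcal D_N]\gg1$. For each $N_0$, L\'evy's zero--one law says that $\PP_b[\bigcup_{N\geqslant N_0}(\mathcal B_N\cup\mathcal D_N)]$ tends almost surely to the indicator of this union as $b\to\infty$. So, almost surely, if $\mathcal A_N(C_1)$ occurs infinitely often, then so does $\mathcal D_N$.

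By Proposition \ref{birth}, almost surely there are therefore infinitely many $N$ for which some $x,q,a$ satisfy
$$
J/2\leqslant\log_2x\leqslant4J,\qquad\log q\leqslant2\sqrt N,\qquad|M_f(x;q,a)|\gg_f\sqrt{x\Psi_N}\,(\log_2x)^{1/4}.
$$
If $J=N$, then $\psi(\sqrt{\log_2x})\leqslant\psi(2\sqrt N)=o(\Psi_N)$ by \eqref{Psi}, and \eqref{lower} follows. For the last assertion, take $J$ so large that $Q(x)\geqslant\e^{2\sqrt N}$ whenever $\log_2x\geqslant J/2$, and use $\psi(\log q)\leqslant\psi(2\sqrt N)=o(\Psi_N)$.\hfill$\square$

\end{document}
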